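\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vv}[1]{\mathbf{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{\bf Badly approximable points on manifolds and Hall's ray}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $\vv y\in\R^n$ let $\cL(\vv y)=\liminf_{q\to\infty}q\,\mathrm{dist}(q\vv y,\Z^n)^n$. Hall proved in 1947 that when $n=1$ the values of $\cL$ fill an interval $[0,\kappa_0]$, and his theorem has only recently been extended to higher dimensions. We show that for every $n\ge2$ and every norm there is $\kappa_0>0$ such that each $\kappa\in[0,\kappa_0]$ is a value of $\cL$ on \emph{every} smooth non-degenerate submanifold $\cM$ of $\R^n$, curves included. The Hausdorff dimension of the level set tends to $\dim\cM$ as $\kappa\to0$. The same holds for linear forms, and hence for small values of integer polynomials of bounded degree. The proof studies minimal sets in the space of lattices that arise from magnifying a curve along a tangent.
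\end{abstract}

\section{Introduction}

Fix a norm $\|\cdot\|$ on $\R^n$. The simultaneous and dual \emph{approximation constants} of $\vv y\in\R^n$ are
$$
\cL(\vv y):=\liminf_{q\to\infty}\ q\min_{\vv p\in\Z^n}\|q\vv y-\vv p\|^n,\qquad
\cL^*(\vv y):=\liminf_{\vv a\in\Z^n,\ \|\vv a\|\to\infty}\|\vv a\|^n\min_{a_0\in\Z}|a_0+\vv a\cdot\vv y|\,.
$$
Both are bounded, by Dirichlet's theorem, and both vanish almost everywhere. They are positive precisely when $\vv y$ is \emph{badly approximable}. The set of values of $\cL$ is, up to taking reciprocals, the \emph{Lagrange spectrum}.

For $n=1$ the spectrum is studied by means of continued fractions, see \cite{CF}. Markov showed that it is discrete above $1/3$. At the other end, Hall \cite{Hall} showed that it contains an interval $[0,\kappa_0]$, now called \emph{Hall's ray}. Analogous rays exist for geodesics in negative curvature \cite{PP} and for Veech surfaces \cite{AMU}. For $n\ge2$ progress is very recent. Cheung, Wang and Zhang \cite{CWZ} obtained a ray for $n=2$ and any norm; they also describe Kleinbock's result for the larger, dynamical, spectrum. The preprint \cite{W} treats higher dimensions, weights and level sets. In these works $\vv y$ ranges over the whole space.

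Suppose now that $\vv y$ must lie on a submanifold $\cM$ of $\R^n$. Following \cite{KM}, $\cM$ is \emph{non-degenerate} at a point if the partial derivatives of positive order of a local parametrisation span $\R^n$ there. Whether such a manifold carries any badly approximable points is already a difficult question, which goes back to Davenport. That they form a set of full Hausdorff dimension was proved by Badziahin and Velani \cite{BV} for planar curves, by Beresnevich \cite{B} for analytic manifolds and by Yang \cite{Y} in the differentiable case. Winning properties are established in \cite{BNY,DS}, and Koivusalo and Ward \cite{KW} show that the dimension drops if a uniform constant is imposed.

These results produce points of $\cM$ whose constant is positive, but they do not prescribe its value. Our goal is to do so. We have found no result in the literature which gives an interval of values on a manifold of positive codimension. Below, `smooth' means $C^\infty$ and $\dim$ is Hausdorff dimension.

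\begin{thm}\label{t1}
Let $n\ge2$. There are $\kappa_0,\beta>0$, depending only on $n$ and the norm, with the following property. Let $\cM$ be a smooth submanifold of $\R^n$ which is non-degenerate at some point. Then
$$
[0,\kappa_0]\subset\cL(\cM)\,.
$$
Furthermore, for $0<\kappa\le\kappa_0$,
\begin{equation}\label{dim1}
\dim\{\vv y\in\cM:\cL(\vv y)=\kappa\}\ \ge\ \dim\cM-\kappa^\beta .
\end{equation}
The same statements hold for $\cL^*$.
\end{thm}

Thus one ray serves for all manifolds, however small. For the Veronese curve we obtain Hall's theorem for polynomials of any degree. Write $H(f)$ for the largest absolute value of a coefficient of $f$.

\begin{cor}
For every $n\ge2$ and every sufficiently small $\kappa\ge0$ there is a real number $x$ such that
$$
\liminf_{f\in\Z[X],\ \deg f\le n,\ H(f)\to\infty}H(f)^n|f(x)|=\kappa\,.
$$
\end{cor}

\begin{proof}
If $|x|<1/3$, $|f(x)|\le1$ and $H(f)$ is large, then $H(f)$ is attained by a non-constant coefficient. So the left hand side is $\cL^*(x,\dots,x^n)$ for the maximum norm.
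\end{proof}

Theorem~\ref{t1} is a case of a statement about general functions on the space of lattices. We first set up the language for it and explain the plan of the proof.

\section{The main ingredients}\label{s2}

From now on $n\ge2$, and $|\cdot|$ denotes the Euclidean norm of a vector or the Lebesgue measure of a set. Let $X$ be the space of unimodular lattices in $\R\times\R^n$ and let $L^*$ be the dual of $L\in X$. Dual vectors are written $\xi=(\xi_0,\xi')$. We use the theorems of Minkowski and Mahler \cite{Cas} freely. Put
$$
g_t:=\diag(e^{-nt},e^tI_n),\qquad U(\vv y)(q,\vv w):=(q,\vv w+q\vv y),\qquad\Lambda_{\vv y}:=U(\vv y)\Z^{n+1},
$$
so that $g_tU(\vv y)g_{-t}=U(e^{(n+1)t}\vv y)$.

A \emph{gauge} is a continuous function $\Delta:X\to(0,\infty)$ such that $\{\Delta\ge\kappa\}$ is compact for every $\kappa>0$. Let
$$
\cL_\Delta(\vv y):=\liminf_{t\to\infty}\Delta(g_t\Lambda_{\vv y})\,.
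$$
If $\Delta(L)$ is the minimum of $\max\{|q|,\|\vv w\|\}^{n+1}$ over non-zero $(q,\vv w)\in L$, then $\cL_\Delta=\cL$, because $\inf_t\max\{e^{-nt}|q|,e^t\|\vv w\|\}^{n+1}=|q|\,\|\vv w\|^n$. The same minimum taken over $L^*$ gives $\cL^*$. This is Dani's correspondence \cite{Dani}.

Non-degeneracy enters only through the following case of a theorem of Bernik, Kleinbock and Margulis \cite[Theorem~1.4]{BKM}.

\begin{thm}[Bernik--Kleinbock--Margulis]\label{bkm}
Let $F$ be a smooth curve in $\R^n$ with $\det(F',\dots,F^{(n)})\ne0$ at a given point. Then there are an interval $I_0$ about this point and $C>0$ such that, whenever $0<\eta\le1\le T$, $K>0$ and $\eta KT^{n-1}\le1$, the set of $x\in I_0$ for which
$$
|a_0+\vv a\cdot F(x)|<\eta,\qquad|\vv a\cdot F'(x)|<K,\qquad0<|\vv a|<T
$$
has an integer solution has measure at most $C\max\{\eta,(\eta KT^{n-1})^{1/(n+1)}\}^{1/(2n-1)}$.
\end{thm}

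Next, fix an integer $R\ge100$. A \emph{tree} $\cT$ is obtained from a compact interval, its \emph{root}, by dividing it into $R$ equal closed parts, keeping some of them as \emph{children}, and repeating this with every child. The intervals obtained are the \emph{nodes}, and $[\cT]$ is the limit set. The tree is \emph{thick} if every node has at least $0.99R$ children. If the roots of a sequence of thick trees converge to an interval of positive length, then a subsequence converges, level by level, to a thick tree. We need a simple variant of the gap lemmas that originate in \cite{Hall}.

\begin{lem}\label{gap}
Let $\cT,\cT'$ be thick trees whose roots have length $1$ and contain $[-\frac13,\frac13]$. If $\chi$ is within $0.01$ of the identity in $C^1[-1,1]$, then $\chi(y)\in[\cT']$ for infinitely many $y\in[\cT]$.
\end{lem}

\begin{proof}
Call nodes $J,J'$ of the two trees \emph{linked} if $|J|=|J'|$ and $|\chi(J)\cap J'|\ge|J|/4$. The roots are linked. If $J,J'$ are linked, at least $R/5$ of the $R$ parts $K$ of $J$ have $\chi(K)\subset J'$. For each of them $\chi(K)$ overlaps some part of $J'$ in length at least $|K|/4$, and each part of $J'$ arises at most three times. So at least $R/5-4R/100\ge3$ children of $J$ are linked to children of $J'$. Now iterate.
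\end{proof}

Here is the plan. On a curve, requiring a given rational point to approximate with constant exactly $\kappa$ typically leaves only isolated points, and so no room to avoid later rational points. We therefore do not aim at a particular rational point. We consider instead the set $\cR$ of lattices that orbits from the curve can approach while $\Delta$ stays essentially above $\kappa$. In \S\ref{s5} we show that compact invariant subsets of $\cR$ can be pushed, within $\cR$, by matrices commuting with $g_t$ until they almost touch the level $\kappa$. The Cantor construction of \S\ref{s4} supplies a first invariant set, and it allows us to start again after each such visit.

\section{The general statement}

Put $c:=R^{-30n}$ and define the compact set
$$
\Omega_R:=\big\{L\in X:\max\{|\xi_0|,|\xi'|\}\ge c^{1/(n+1)}\text{ for all }\xi\in L^*\setminus\{0\}\big\}.
$$

\begin{thm}\label{main}
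There are $\delta>0$ and $R_0$, depending only on $n$, such that the following holds. Let $\cM$ be as in Theorem~\ref{t1}, let $\Delta$ be a gauge and let $R\ge R_0$. If $0<\kappa\le\min_{\Omega_R}\Delta$, then
$$
\dim\{\vv y\in\cM:\cL_\Delta(\vv y)=\kappa\}\ \ge\ \dim\cM-R^{-\delta}.
$$
\end{thm}

\begin{proof}[Proof of Theorem~\ref{t1}]
By Mahler's transference theorem, the two gauges of \S\ref{s2} are $\gg c^n=R^{-30n^2}$ on $\Omega_R$. For small $\kappa>0$ we may therefore take $R=\lfloor\kappa^{-1/(60n^2)}\rfloor$, which gives \eqref{dim1}. The value $0$ is taken at any point of $\cM$ with a rational coordinate.
\end{proof}

\begin{rem}
Some condition on $\cM$ is necessary, since $\cL_\Delta$ vanishes on rational hyperplanes.
\end{rem}

\begin{rem}\label{fibre}
It is enough to prove Theorem~\ref{main} for curves as in Theorem~\ref{bkm}. This is Sprind\v zuk's fibering argument, cf.\ \cite{B}. At a non-degenerate point, the Taylor series of $1$ and of the $n$ coordinate functions are linearly independent. Give the $d=\dim\cM$ parameters positive weights $w_i$ which are independent over $\Q$, and choose a basis of the span of these functions with distinct monomials of lowest weight. After a small perturbation and a rescaling the $w_i$ are integers, and the substitution $x_i=x^{w_i}$ gives $n+1$ functions with distinct finite orders of vanishing. Their Wronskian is non-zero for small $x\ne0$. Translates of a short arc of this curve in the parameter space foliate an open piece of $\cM$ by curves with non-zero Wronskian. By \cite[Theorem~7.7]{Mat}, a set meeting every leaf in dimension at least $\alpha>0$ has dimension at least $d-1+\alpha$.
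\end{rem}

\section{An avoidance theorem for curves}\label{s4}

Let $F$ and $I_0$ be as in Theorem~\ref{bkm}, with $|F'|=1$ and $F''$ bounded, and write $\Lambda(x,t):=g_t\Lambda_{F(x)}$. A \emph{form} is a function $h(x)=a_0+\vv a\cdot F(x)$ with $a_0\in\Z$ and $\vv a\in\Z^n\setminus\{0\}$. Its \emph{height} and its \emph{slope} at $x$ are
$$
H:=|\vv a|,\qquad G:=\max\{|h'(x)|/H,\ H^{-1/8}\}\le1\,.
$$
The vectors of $\Lambda(x,t)^*$ with $\xi'\ne0$ are
\begin{equation}\label{dual}
\xi=(e^{nt}h(x),-e^{-t}\vv a)\,.
\end{equation}

Let $P$ run over $1,2,4,\dots$ and put $r=P^{-n-1}$. A \emph{flat cell} of order $P$ is an interval $[kr,(k+1)r]\subset I_0$, $k\in\Z$, at some point of which a form with $P/2<H\le P$ satisfies $|h|<H^{-n+1/32}$ and $|h'|\le H^{7/8}$. These inequalities hold up to constants on the whole cell. By Theorem~\ref{bkm} the union $\cE(P)$ of these cells has measure $O_F(r^{3\delta})$ for some $\delta=\delta(n)>0$. We fix such a $\delta\le1/(4n+2)$ and set
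$$
s:=1-\delta,\qquad\nu:=\frac{2n}{2n+1},\qquad\text{so that}\quad s-\nu\ge\frac1{4n+2}\,.
$$

Call an interior point $x_*$ of $I_0$ \emph{typical} if no form vanishes at $x_*$ and, for all large $P$,
\begin{equation}\label{typ}
|J\cap\cE(P)|\le r^{2\delta}|J|\quad\text{for every interval $J\ni x_*$ with $|J|\ge r$}.
\end{equation}
The intervals violating this inequality have a union of measure at most $2r^{-2\delta}|\cE(P)|$, which is covered by $O_F(r^{\delta-1})$ intervals of length $r$. Hence the points that are not typical form a set of dimension at most $1-\delta$.

In the rest of this section implied constants depend only on $n$, and $R\ge R_0(n)$ is large. The next theorem is in the tradition of \cite{BV,B}. The idea of keeping further away from forms of small slope is taken from \cite{BNY}, and the potential function in the proof is modelled on the potential game of \cite{FSU}.

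\begin{thm}\label{avoid}
Let $x_*$ be typical, let $t$ be sufficiently large in terms of $F,x_*,R$, and put $\rho=e^{-(n+1)t}$. Let $I\subset[x_*-t\rho,x_*+t\rho]$ be a closed interval of length $\rho$. Suppose that $x_0\in I$ and $0<c_1\le1$ satisfy
\begin{equation}\label{start}
\max\{|h(x_0)|,\rho|h'(x_0)|\}\,H^n\ge c_1(He^{-t})^{1/8}\quad\text{for all forms with }H\le e^{16t/15}.
\end{equation}
Then there is a tree $\cT$ with root $I$, in which every node has at least $R-6R^s$ children, such that for all $x\in[\cT]$ and all forms $h$
\begin{equation}\label{phi}
|h(x)|H^n\ge\varphi(H,G):=c\min\big\{G^{-1/4},\ c_1(He^{-t})^{1/16},\ c_1(He^{-t})^{1/4}\big\}.
\end{equation}
\end{thm}

\begin{proof}
Say that $h$ is \emph{dangerous} at $x$ if \eqref{phi} fails. If in addition $|h'(x)|>H^{7/8}$, it has \emph{type} $(P,S)$ at $x$, where $P/2<H\le P$, $S/2<G\le S$ and $S\in\{1,\frac12,\frac14,\dots\}$. Thus $S\ge P^{-1/8}$. Let $D(P,S)$ be the set of $x\in I$ at which some form has type $(P,S)$ and no form of height at most $P/2$ is dangerous. For each type put
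$$
\varphi:=\varphi(P,S),\qquad r:=\varphi P^{-n-1}S^{-1},\qquad\ell:=c^{1/2}P^{-n-1}S^{-3/2},
$$
and note that $r/\ell\le c^{1/2}S^{1/4}$. A \emph{cell of type} $(P,S)$ is an interval $[kr,(k+1)r]$ meeting $D(P,S)$.

Choose a large $P_0$ beyond which \eqref{typ} holds. No form vanishes at $x_*$ and $t$ is large, so no form of height at most $P_0$ is dangerous on $I$, and we disregard flat cells of order at most $P_0$. By considering a dangerous form of least height, we see that every $x\in I$ at which \eqref{phi} fails lies in a flat cell or in a cell of some type. For an interval $J\subset I$ define
$$
\Phi(J):=\sum_K(|K|/|J|)^s,
$$
where $K$ runs over the cells meeting $J$ which are flat or are of a type with $\ell\ge|J|$.

\medskip\noindent\emph{Counting forms.} Let $J\subset I$ with $|J|\le3\ell$, let $x_1\in J$, and put $A:=|J|P^{n+1}S=\varphi|J|/r$. Suppose that $h$ has type $(P,S)$ somewhere in $J$. Since $|J|\le\min\{\rho,3P^{-2}\}$ and $t$ is large, $h'$ varies by at most $PS/8$ on $J$. Hence $PS/8\le|h'|\le2PS$ on $J$, and $h$ accounts for $O(1)$ cells of this type there. Its coefficients lie in a symmetric convex body
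$$
\cB:\qquad|h(x_1)|\ll(\varphi+A)P^{-n},\qquad|h'(x_1)|\le2PS,\qquad|\vv a|\le P
$$
of volume $\ll(\varphi+A)S\ll c^{1/2}$. As $c$ is small, the integer points of $\cB$ span a space of dimension at most $n$. The first bound defining $\cB$ is less than $1$, so the non-zero ones have $\vv a\ne0$. Therefore, for $0<\theta\le1$,
\begin{equation}\label{count}
\theta\cB\cap\Z^{n+1}=\{0\}\quad\Longrightarrow\quad\#(\cB\cap\Z^{n+1})\le(1+2/\theta)^n.
\end{equation}

\medskip\noindent\emph{The root.} We claim that $\Phi(I)\le R^{-s}$. By \eqref{typ}, at most $2r^{2\delta-1}(t\rho+r)$ flat cells of length $r$ meet $I$. This is less than $1$ if $r>t\rho$. The remaining flat cells contribute $\ll\sum_rt\rho^\delta r^\delta\ll t\rho^\delta$.

Now take a type with $\ell\ge\rho$. Then $(Pe^{-t})^{n+1}\le P^{3/16}$, and so $P\le e^{16t/15}$. Form $\cB$ with $J=I$ and $x_1=x_0$, and let $\psi:=c_1(Pe^{-t})^{1/8}$. Then
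\begin{equation}\label{ratio}
\varphi/\psi\le c\min\{(Pe^{-t})^{-1/16},(Pe^{-t})^{1/8}\}\le c\,.
\end{equation}
If $\theta\le1$ and $\theta\cB$ contains a form, then \eqref{start} gives $\theta^{n+7/8}(\varphi+A)\gg\psi$. So there are no cells of this type unless $A\gg\psi$, and in that case there are $\ll(A/\psi)^\nu$ of them by \eqref{count}. They contribute
$$
\ll(A/\psi)^\nu(\varphi/A)^s=(\varphi/\psi)^s(\psi/A)^{s-\nu}.
$$
Summing over $S$, and then over $P$ by \eqref{ratio}, we get $O(c^s)$. The claim follows.

\medskip\noindent\emph{New terms.} Let $J'\subset I$ and take a type with $|J'|\le\ell<R|J'|$. Then $r/|J'|\le Rc^{1/2}S^{1/4}<1$. Let $J$ be the part of $I$ within distance $|J'|$ of $J'$. A cell of this type which meets $J'$ contains a point of $J\cap D(P,S)$. If there is such a point, take it as $x_1$. For a form in $\theta\cB$, with slope $G$ at $x_1$,
$$
|h(x_1)|H^nG^{1/4}\ll\theta^{n+1/2}(\varphi+A)S^{1/4},\qquad
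|h(x_1)|H^{n-b}\ll\theta^{n+1/2}(\varphi+A)P^{-b}\quad(b=\tfrac1{16},\tfrac14).
$$
If $\theta\le1/2$ is a small constant multiple of $(1+A/\varphi)^{-1/(n+1/2)}$, such a form is dangerous at $x_1$ and has height at most $P/2$, which is impossible. By \eqref{count} the type contributes $\ll(r/|J'|)^{s-\nu}$ to $\Phi(J')$. For each $S$ there are $O(\log R)$ relevant $P$, so all these types together contribute $O((Rc^{1/2})^{s-\nu}\log R)$. This is at most $\frac12R^{-s}$.

\medskip\noindent\emph{The tree.} We keep the intervals with $\Phi\le R^{-s}$. Let $J$ be one of them. Each cell counted in $\Phi(J)$ has length at most $|J|/R$, so it meets at most three of the $R$ parts $J'$ of $J$. These cells contribute at most $3R^s\Phi(J)\le3$ to $\sum\Phi(J')$, and so more than $\frac12R^{-s}$ to at most $6R^s$ of the $\Phi(J')$. All other parts are kept. Finally, no $x\in[\cT]$ lies in a cell, since otherwise $\Phi(J)\ge1$ for all short nodes $J\ni x$.
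\end{proof}

Call a tree \emph{good from time $\tau\ge0$} if every node has at least $R-6R^s$ children and there is $H_0$ such that for all $x\in[\cT]$
\begin{equation}\label{good}
|h(x)|H^n\ge c\,G^{-1/4}\quad(H\ge H_0),\qquad\Lambda(x,t')\in\Omega_R\quad(t'\ge\tau).
\end{equation}
Good trees are thick, since $R$ is large.

\begin{cor}\label{c2}
The tree of Theorem~\ref{avoid} is good from time $t+T_1$, where $T_1=\log(c^{-1}c_1^{-16})$. In particular, good trees exist.
\end{cor}

\begin{proof}
As $G^{-1/4}\le H^{1/32}$, the first part of \eqref{good} follows from \eqref{phi}. Let $H_1=c_1^{-16}e^t$. By \eqref{phi}, $|h(x)|H^n\ge c$ if $H\ge H_1$, and $|h(x)|\ge cH_1^{-n}$ otherwise. With \eqref{dual} this gives the second part. For existence take $x_0=x_*$ and any large $t$. Then \eqref{start} holds for some $c_1>0$, because no form vanishes at $x_*$.
\end{proof}

\section{An intermediate value theorem in the space of lattices}\label{s5}

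This section does not involve the curve. Fix a unit vector $\omega\in\R^n$ and put
$$
u(y):=U(y\omega),\qquad E:=\R\times\R\omega,\qquad|\xi|_E:=\max\{|\xi_0|,|\xi'\cdot\omega|\}.
$$
The \emph{fibre} of $Z\subset X$ at $L$ is $\{y\in\R:u(y)L\in Z\}$. We say that $Z$ is
\begin{itemize}
\item \emph{thick} if its fibre at each $L\in Z$ contains $[\cT]$ for a thick tree $\cT$ whose root contains $0$ and has length in $[1,R]$;
\item \emph{regular} if $|\xi|_E\,|\xi'|^{n-1/4}$ is bounded away from $0$ for $L\in Z$ and $\xi\in L^*$ with $|\xi'|\ge1$;
\item \emph{basic} if it is non-empty, compact, thick, regular and invariant under all $g_t$, $t\in\R$.
\end{itemize}
By passing to multiples of $\xi$, the bound $1$ in the definition of regularity may be replaced by any positive constant. Thickness and regularity pass to closures.

\begin{thm}\label{ivt}
Let $\Delta$ be a gauge and $\kappa>0$. Suppose that $\cR\subset\{\Delta\ge\kappa\}$ contains a basic set and satisfies:
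\begin{itemize}
\item[\rm(R1)] if $L\in\cR$, $y\in\R$ and $\Delta(g_tu(y)L)\ge\kappa$ for all $t\in\R$, then $g_tu(y)L\in\cR$ for all $t$;
\item[\rm(R2)] the closure of every regular subset of $\cR$ lies in $\cR$.
\end{itemize}
Then for every $\eps>0$ there is a basic set $Z\subset\cR$ with $\min_Z\Delta<\kappa+\eps$.
\end{thm}

We look for extra invariance of a minimal set, as in Margulis's proof of the Oppenheim conjecture \cite{Mar}. It comes from commuting an expanded direction with a contracted one, an idea familiar from Brin's transitivity groups \cite{Brin}.

Let $N$ be the group of matrices $\diag(\lambda,M)\in\SL_{n+1}(\R)$ with $\lambda>0$ and $M\omega\in\R_{>0}\,\omega$. Each $z\in N$ commutes with $g_t$, and $zu(y)z^{-1}=u(\mu y)$ for some $\mu>0$. Hence $zZ$ is basic whenever $Z$ is, and the union of the $zZ$ over a compact set of $z$ is regular. For a non-zero linear functional $\sigma$ on $\R^n$ and $1+\lambda\sigma(\omega)>0$, let $m_\sigma(\lambda)\in N$ be the element with
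$$
M\vv w=\vv w+\lambda\sigma(\vv w)\omega\,.
$$
These elements form a one-parameter group $N_\sigma$.

\begin{lem}\label{unb}
Let $L$ belong to a basic set, let $\sigma\neq0$ and $\sigma(\omega)=0$. As $\lambda$ runs over any half-line, $m_\sigma(\lambda)L$ leaves every compact subset of $X$.
\end{lem}

\begin{proof}
No non-zero $\xi\in L^*$ has $\xi'\cdot\omega=0$. Otherwise the vectors $(e^{nt}\xi_0,e^{-t}\xi')$, $t\to-\infty$, would contradict compactness if $\xi'=0$ and regularity if $\xi'\ne0$. By Kronecker's theorem both halves of the line $\R(0,\omega)$ are dense in $\R^{n+1}/L$. So $L$ contains vectors $(q,\vv w+\mu\omega)$ with $(q,\vv w)$ as short as we please, $\sigma(\vv w)>0$ and $\mu$ large of either sign. The element $m_\sigma(-\mu/\sigma(\vv w))$ takes such a vector to $(q,\vv w)$.
\end{proof}

Let $g$ be the element $g_t$ with $e^{(n+1)t}=R$. The \emph{core} $Z^\circ$ of a basic set $Z$ consists of those $L\in Z$ such that, for every $i\in\Z$, the fibre of $Z$ at $g^iL$ contains the limit set of a thick tree whose root has length $1$ and contains $[-\frac13,\frac13]$. It is compact and $gZ^\circ=Z^\circ$.

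\begin{lem}\label{core}
Let $Z$ be basic.
\begin{itemize}
\item[\rm(a)] The fibre of $Z^\circ$ at some $L\in Z^\circ$ is infinite.
\item[\rm(b)] Let $L,pL\in Z^\circ$, where $p\in\SL_{n+1}(\R)$ is close to the identity and $pE=E$. For $|y|\le1$ define $\chi(y)$ by requiring $p_y:=u(\chi(y))\,p\,u(-y)$ to preserve $\R\times\{0\}$, and let $z_y:=\lim_{t\to\infty}g_tp_yg_{-t}\in N$. Then $Z\cap z_yZ\ne\emptyset$ for infinitely many $y$.
\item[\rm(c)] There are $\sigma\ne0$ and non-zero $\lambda_k\to0$ such that $Z\cap m_\sigma(\lambda_k)Z\ne\emptyset$.
\end{itemize}
\end{lem}

\begin{proof}
(a) By invariance, the fibre at some $L_0\in Z$ contains the limit set of a thick tree with root of length $1$. Keep only the children lying in the middle third of their parent; each node retains at least three. If $y$ is in the limit set of this subtree, then $g^ju(y)L_0$ satisfies the condition defining the core for all $i\ge-j$. So every limit of such lattices with $j\to\infty$ is in $Z^\circ$. Fix $y$ and pass to a sequence of $j$ along which $g^ju(y)L_0\to L$ and the subtrees below the level $j$ nodes containing $y$, magnified about $y$ by $R^j$, converge. The limiting tree has an infinite limit set, which lies in the fibre of $Z^\circ$ at $L$.

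(b) The map $\chi$ is fractional linear and close to the identity. By Lemma~\ref{gap}, for infinitely many $y$ both $u(y)L$ and $u(\chi(y))pL=p_yu(y)L$ lie in $Z$. Apply $g_t$ and let $t\to\infty$ along a suitable sequence.

(c) Measure matrices by the largest norm of their four blocks with respect to $\R\times\R^n$. Choose $r_0>0$ such that $p\mapsto pL'$ is injective on $\|p-I\|\le r_0$ for all $L'\in Z$. Take $L$ as in (a) and let $0<\eta<r_0/R$. Pick many points of its fibre, and then $i$ large. By compactness two of these points, $y\ne y'$, satisfy
$$
g^iu(y')L=p\,g^iu(y)L,\qquad\|p-I\|<\eta,\qquad R^i|y'-y|>r_0\,.
$$
The same two orbits are related at time $i-j$ by $p_j=g^{-j}pg^j$. This conjugation multiplies the upper right block by $R^j$ and the lower left block by $R^{-j}$. Choose $j_0\ge0$ with $r_0/R<R^{i-j_0}|y'-y|\le r_0$. The upper right block of $p_{j_0}$ has norm exceeding $r_0$. Indeed, otherwise injectivity gives $p_{j_0}=u(R^{i-j_0}(y'-y))$, whose lower left block is too large. So for some $j\ge0$ the upper right block of $p_j$ has norm in $(r_0/R,r_0]$. Letting $\eta\to0$ we find $\sigma\ne0$ and $L_1$ with
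$$
L_1,\ v(\sigma)L_1\in Z^\circ,\qquad\text{where}\quad v(\sigma)(q,\vv w):=(q+\sigma(\vv w),\vv w).
$$
Now apply (b) to $g^kL_1$ and $p=v(R^{-k}\sigma)$, choosing $y\ne0$. A direct computation gives $\chi(y)=y/(1-yR^{-k}\sigma(\omega))$ and $z_y=m_\sigma(R^{-k}\chi(y))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ivt}]
Suppose, to the contrary, that
\begin{equation}\label{margin}
\Delta\ge\kappa+\eps\quad\text{on every basic subset of }\cR.
\end{equation}
A subset $Z'$ of a basic set $Z$ is \emph{saturated} if it is closed, $g_t$-invariant and contains every lattice of $Z$ of the form $u(y)L$, $L\in Z'$. Non-empty saturated subsets are basic, and each contains a minimal one by Zorn's lemma. Call a basic set $Z$ \emph{rigid} if for every $z\in N$
$$
zZ\subset\{\Delta\ge\kappa\}\quad\text{and}\quad zZ\cap\cR\ne\emptyset\qquad\Longrightarrow\qquad zZ\subset\cR\,.
$$
Under the two hypotheses on the left, $\{L\in Z:zL\in\cR\}$ is non-empty and saturated, by (R1) and (R2). So minimal saturated sets are rigid.

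\medskip\noindent\emph{Step 1: sliding a rigid set.} Let $Z$ be rigid and let $\sigma$ have the property in Lemma~\ref{core}(c). We claim that for $z\in N$
\begin{equation}\label{slide}
zZ\subset\cR\quad\Longrightarrow\quad zN_\sigma Z\subset\cR\,.
\end{equation}
The set $\Sigma$ of $m\in N_\sigma$ with $zmZ\subset\cR$ contains the identity and is closed by (R2). Write $m_k=m_\sigma(\lambda_k)$. Let $m\in\Sigma$ lie in a given compact arc and let $k$ be large in terms of this arc. By \eqref{margin}, $\Delta\ge\kappa$ on the sets $zmm_k^{\pm1}Z$. They meet $zmZ$, so by rigidity $mm_k^{\pm1}\in\Sigma$. Hence $\Sigma$ is dense in $N_\sigma$, and \eqref{slide} follows.

\medskip\noindent\emph{Step 2: a second diagonal flow.} Apply Step 1 to a minimal saturated subset $Z$ of the given basic set. Since $\cR$ is relatively compact, Lemma~\ref{unb} shows that $\sigma(\omega)\ne0$, and we normalise $\sigma(\omega)=1$. Then
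$$
\R^{n+1}=E\oplus B,\qquad B:=\{0\}\times\ker\sigma\ne\{0\}.
$$
The group $A$ generated by the $g_t$ and $N_\sigma$ consists of all unimodular maps acting by positive scalars on $\R\times\{0\}$, on $\R(0,\omega)$ and on $B$. It contains $b_l:=e^{(n-1)l}I_E\oplus e^{-2l}I_B$, which commutes with every $u(y)$.

Let $Y$ be the union of all $A$-invariant thick subsets of $\cR$. It contains $AZ$. It is relatively compact and $b_l$-invariant, so Mahler's criterion gives $|\xi|_E^2\,|\xi|^{n-1}\gg1$ for non-zero $\xi\in L^*$, $L\in Y$. Thus $Y$ is regular. By (R2) and maximality it is closed, and so basic.

Let $Z'$ be any minimal saturated subset of $Y$, and let $\sigma'$ be given for it by Lemma~\ref{core}(c). By \eqref{slide}, $AN_{\sigma'}Z'\subset\cR$. Write $\sigma'=\sigma'(\omega)\sigma+\sigma''$. If $\sigma''\ne0$, then $N_\sigma m_{\sigma'}(\lambda)$ contains $m_{\sigma''}(\lambda/(1+\lambda\sigma'(\omega)))$. This parameter covers a half-line, contrary to Lemma~\ref{unb}. Hence $N_{\sigma'}=N_\sigma$.

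Choose $W$ minimal among the non-empty $A$-invariant saturated subsets of $Y$. We claim that $W$ is rigid. Let $z$ satisfy the hypotheses in the definition. The saturated set $W_z=\{L\in W:zL\in\cR\}$ contains some minimal $Z'$, and so it contains $AZ'$ by \eqref{slide}. Hence $\bigcap_{a\in A}aW_z$ is non-empty, $A$-invariant and saturated. It therefore equals $W$, as required.

\medskip\noindent\emph{Step 3: nearby points of $W^\circ$.} We show that
\begin{equation}\label{block}
L,pL\in W^\circ\ \text{ and $p$ close to $I$}\quad\Longrightarrow\quad pE=E,\ \ pB=B\,.
\end{equation}
Blocks now refer to $E\oplus B$. Conjugation by $b_l$ multiplies the block $B\to E$ by $e^{(n+1)l}$ and the block $E\to B$ by $e^{-(n+1)l}$. Also $b_lW^\circ=W^\circ$.

Suppose that there are pairs as in \eqref{block} with $p\to I$ and with non-zero block $B\to E$. Applying suitable $b_l$, $l\ge0$, and passing to a limit, we obtain $L,(I+\pi)L\in W^\circ$, where $\pi$ is a small non-zero map $B\to E$, extended by zero on $E$. For this pair Lemma~\ref{core}(b) has $\chi(y)=y$ and $p_y=I+u(y)\pi$. For all but at most one $y$ we get $z_y=m_{\sigma'}(1)$ with $\sigma'\ne0$ and $\sigma'(\omega)=0$. So $W$ meets $m_{\sigma'}(1)W$ for one such $\sigma'$. Conjugating by $b_l$, we see that it meets $m_{\sigma'}(\lambda)W$ for all $\lambda>0$. Then \eqref{slide} contradicts Lemma~\ref{unb}.

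Thus the block $B\to E$ vanishes for all close pairs. It follows that the bijections $b_l$, $l\ge0$, of $W^\circ$ are equicontinuous. By the Arzel\`a--Ascoli theorem some sequence of them with $l\to\infty$ converges uniformly. Taking quotients of its terms we find $l_k\to\infty$ such that $b_{l_k}$ tends to the identity on $W^\circ$. Hence $pL=\lim b_{l_k}pL=p_0L$, where $p_0$ is the block diagonal part of $p$. Both $p$ and $p_0$ are close to $I$, so $p=p_0$.

\medskip\noindent\emph{Step 4: symmetries of $W$.} Let $\mathcal G$ be the closed group of $M\in\SL(B)$ with $(I_E\oplus M)W=W$. For a block diagonal map $p$ with $\det p|_B>0$, let $\bar p\in\SL(B)$ be the positive multiple of $p|_B$ of determinant $1$. We claim that $\bar p\in\mathcal G$ for all sufficiently close pairs as in \eqref{block}.

Lemma~\ref{core}(b) gives $z\in A(I_E\oplus\bar p)$, close to $I$, such that $W$ meets $zW$. By \eqref{margin} and rigidity, $zW\subset\cR$. Since $z$ commutes with $A$, the definition of $Y$ gives $zW\subset Y$. Consequently $\{L\in W:zL\in W\}$ is saturated in $Y$, as well as non-empty and $A$-invariant. So $zW\subset W$. The same applies to $z^{-1}$, and the claim follows.

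\medskip\noindent\emph{Step 5: a number field.} Take $L\in W^\circ$ as in Lemma~\ref{core}(a), and $y$ with $u(y)L\in W^\circ$. By compactness and \eqref{block} there are $i\ge0$, arbitrarily large $j$, and block diagonal $p$ arbitrarily close to $I$, such that $g^{i+j}u(y)L=p\,g^iu(y)L$. Then
\begin{equation}\label{gamma}
\gamma:=(g^iu(y))^{-1}\,p^{-1}g^j\,(g^iu(y))
\end{equation}
is block diagonal, $\gamma L=L$ and $\bar\gamma=\bar p^{\,-1}\in\mathcal G$. Let $\Gamma$ be generated by all such $\gamma$ with $j$ large and $p$ close to $I$.

One eigenvalue of $\gamma$ is close in ratio to $R^{-jn/(n+1)}$, and all the others are close in ratio to $R^{j/(n+1)}$. The characteristic polynomial is integral with constant term $\pm1$ and has only one root in the closed unit disc, so it is irreducible. As $j\to\infty$ the contracted eigenline tends to $\R(1,-y\omega)$. Varying $y$, we obtain elements $\gamma_1,\gamma_2,\gamma_3$ of the form \eqref{gamma} with distinct contracted eigenlines. A map of $E$ commuting with all three is scalar. In particular $\Gamma$ is not abelian.

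Let $V=L\otimes\Q$ and let $K$ be the commutant of $\Gamma$ in $\mathrm{End}_\Q(V)$. The element $\gamma_1$ acts irreducibly, so $K$ is a subfield of the number field $\Q[\gamma_1]$, and by the double centraliser theorem $\Gamma$ spans $\mathrm{End}_K(V)$ over $\Q$. Hence $\dim_KV\ge2$. Moreover, the $\Gamma$-invariant subspaces of
$$
\R^{n+1}=\bigoplus_{v\mid\infty}V_v,\qquad V_v:=V\otimes_KK_v,
$$
are the sums of the $V_v$. It follows that $\dim_KV=2$, that $E=V_w$ for a real place $w$, and that $B=\bigoplus_{v\ne w}V_v$.

The adjoint action of $\Gamma$ on $\mathfrak{sl}_K(V)$ is absolutely irreducible. For otherwise $\Gamma$ preserves a line or a pair of lines in $E\otimes\C$. A line is impossible because $\Gamma$ spans $\mathrm{End}(E)$, and a pair would have to be the pair of eigenlines of each of $\gamma_1,\gamma_2,\gamma_3$. The adjoint trace of $\gamma_1$ is an element of $K$ which is large at $w$ and close to $3$ at every other embedding. It therefore generates $K$, and the adjoint representations at distinct embeddings of $K$ are inequivalent. We conclude that every $\Gamma$-invariant real subspace of $\bigoplus_{v\ne w}\mathfrak{sl}(V_v)$ is a sum of some of the summands.

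Now take a sequence of elements \eqref{gamma} with $p\to I$. Each has a non-trivial commutator with one of $\gamma_1,\gamma_2,\gamma_3$. These commutators are $K$-linear, so they are non-trivial on $B$, where they tend to the identity. Thus the closure of $[\Gamma,\Gamma]|_B$ is a non-discrete subgroup of $\mathcal G\cap\prod_{v\ne w}\SL(V_v)$. Its Lie algebra is non-zero and $\Gamma$-invariant, and so $\SL(V_v)\subset\mathcal G$ for some $v\ne w$.

Finally, let $0\ne e\in L$. There are elements of $\SL(V_v)$ that multiply the $v$-component of $e$ by arbitrarily small positive numbers. They make the covolume of the sublattice $L\cap Ke$ arbitrarily small. This contradicts the compactness of $W$ and proves the theorem.
\end{proof}

\section{Proof of Theorem~\ref{main}}

By Remark~\ref{fibre} we may work with the curve of \S\ref{s4}. Let $\Delta,R,\kappa$ be as in the theorem. We use repeatedly that
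\begin{equation}\label{shadow}
\Lambda(x',t)=U\big(e^{(n+1)t}(F(x')-F(x))\big)\Lambda(x,t)\,.
\end{equation}

\begin{lem}\label{step}
Let $\cT$ be good from time $\tau$, let $x_*\in[\cT]$ be typical and let $\eps>0$. For some arbitrarily large $t$, with $\rho=e^{-(n+1)t}$, there is a tree $\cT'$, good from a time $\tau'\ge t$, whose root lies in $[x_*-t\rho,x_*+t\rho]$ and has length at least $\rho/t$, such that
$$
\Big|\min_{\tau\le t'\le\tau'}\Delta(\Lambda(x,t'))-\kappa\Big|\le\eps\qquad\text{for all }x\in[\cT'].
$$
\end{lem}

\begin{proof}
Put $\omega=F'(x_*)$. Call $(x_k,t_k)$ an \emph{approach} to $L$ if $\Lambda(x_k,t_k)\to L$ and
\begin{itemize}
\item[(A1)] $t_k\to\infty$ and $e^{(n+1)t_k}|x_k-x_*|=o(t_k)$;
\item[(A2)] $\liminf_k\min_{\tau\le t\le t_k}\Delta(\Lambda(x_k,t))\ge\kappa$;
\item[(A3)] for each $M\ge1$ there is $C_M\ge1$ such that, for all large $k$, every $\xi\in\Lambda(x_k,t_k)^*$ with $C_M\le|\xi'|\le Me^{t_k/15}$ satisfies $|\xi|_E\,|\xi'|^{n-1/8}\ge M$.
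\end{itemize}
Let $\cR\subset\{\Delta\ge\kappa\}$ be the set of lattices that have an approach. Note that (A1) gives
\begin{equation}\label{negl}
|F'(x_k)-\omega|\,|\xi'|^{n+1}\to0\qquad\text{uniformly for }|\xi'|\le e^{t_k/7}.
\end{equation}
We check the hypotheses of Theorem~\ref{ivt}.

\medskip\noindent\emph{Property} (R1). Let $(x_k,t_k)$ approach $L$, let $y$ be as in (R1) and let $T\in\R$. We claim that
\begin{equation}\label{move}
(x_k+e^{-(n+1)t_k}y,\ t_k+T)\quad\text{approaches}\quad g_Tu(y)L\,.
\end{equation}
Condition (A1) is clear. By \eqref{shadow} the new lattices are $g_TU(y\omega+\vv e_k)\Lambda(x_k,t_k)$ with $|\vv e_k|=O(t_ke^{-(n+1)t_k})$. This gives convergence. It also gives (A3), since $\vv e_k$ is negligible as in \eqref{negl}, while $g_Tu(y)$ changes $|\xi|_E$ and $|\xi'|$ by bounded factors. For (A2) fix a large $T'$. Up to time $t_k-T'$ the new orbit is within $O(e^{-(n+1)T'})$ of the old one. From then until $t_k+T$ it converges to a piece of the orbit of $u(y)L$.

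\medskip\noindent\emph{Property} (R2). Let $L_i\to L$, where the $L_i$ lie in a regular subset of $\cR$. For each $i$ take a sufficiently late term of an approach to $L_i$. The resulting sequence converges to $L$ and satisfies (A1) and (A2). We can arrange that its $i$th term satisfies the inequality of (A3) with $M=i$, starting from some $C^{(i)}$. By closeness to $L_i$ we can also arrange that $|\xi|_E|\xi'|^{n-1/4}\ge c_2$ for $1\le|\xi'|\le C^{(i)}$, with $c_2>0$ independent of $i$. Then $|\xi|_E|\xi'|^{n-1/8}\ge\min\{i,c_2|\xi'|^{1/8}\}$ throughout both ranges, which yields (A3).

\medskip\noindent\emph{A basic set.} Let $Q$ be the set of limits of $\Lambda(x_k,t_k)$ along sequences with $x_k\in[\cT]$ that satisfy (A1). It is a non-empty closed $g_t$-invariant subset of $\Omega_R$. It is thick, as we see by magnifying the subtree around $x_k$ by $e^{(n+1)t_k}$ and passing to a limit. Condition (A2) holds because $\Delta\ge\kappa$ on $\Omega_R$. For large $k$ and $1\le|\xi'|\le e^{t_k/7}$, by \eqref{dual} and \eqref{good}, either
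$$
|\xi_0|\,|\xi'\cdot F'(x_k)|^{1/4}|\xi'|^{n-1/4}\ge c\qquad\text{or}\qquad|\xi_0|\,|\xi'|^n\ge c(e^{t_k}|\xi'|)^{1/32}\ge c|\xi'|^{1/4}.
$$
With \eqref{negl}, both cases give $|\xi|_E|\xi'|^{n-1/4}\ge c/2$. So (A3) holds and $Q$ is regular. Thus $Q$ is a basic subset of $\cR$.

\medskip\noindent\emph{Returning to the curve.} Theorem~\ref{ivt} provides a basic set $Z\subset\cR$ and $L\in Z$ with $\Delta(L)<\kappa+\eps$. Let $(x_k,t_k)$ approach $L$. Choose a large $T$ such that the fibre of $Z$ at $g_TL$ contains $[\cT_0]$ for a thick tree $\cT_0$ with root $J_0\ni0$ of length $1$. Put
$$
t=t_k+T,\qquad I=x_k+\rho J_0,\qquad x_0=x_k+\rho y_0,
$$
where $y_0\in[\cT_0]$ is fixed. If $T$ and then $k$ are large enough, \eqref{shadow} gives $\Delta(\Lambda(x,t_k))\le\kappa+\eps$ for all $x\in I$.

By \eqref{move}, the pairs $(x_0,t)$ form an approach to a point of $Z$. We claim that $|\xi|_E|\xi'|^{n-1/8}$ is bounded away from $0$, uniformly in large $k$, for $\xi\in\Lambda(x_0,t)^*$ with $0<|\xi'|\le e^{t/15}$. By (A2) the lattices $\Lambda(x_0,t')$, $0\le t'\le t$, lie in a fixed compact set. So there is $b\in(0,1)$ such that $\max\{|\xi_0|,|\xi'|\}>b$ for their non-zero dual vectors. If $0<|\xi'|\le b$, we go back to the time at which $|\xi'|$ becomes $b$ and find $|\xi_0||\xi'|^n>b^{n+1}$. For $b\le|\xi'|\le C_1$ the claim follows from the regularity of $Z$, and for larger $|\xi'|$ it is (A3).

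By \eqref{dual} and \eqref{negl}, condition \eqref{start} now holds with $c_1$ independent of $k$. Theorem~\ref{avoid} and Corollary~\ref{c2} give a tree with root $I$ which is good from time $\tau':=t+T_1$, with $T_1$ independent of $k$. This tree and $x_k+\rho\cT_0$ are both thick, so they have a common node $I'$ at any given level $m$. After passing to a subsequence, $I'$ contains $x_k+\rho y_1$ for a fixed $y_1\in[\cT_0]$. By \eqref{move} the pairs $(x_k+\rho y_1,\tau')$ satisfy (A2). Fix $m$ so that $R^{-m}e^{(n+1)T_1}$ is small enough. Then, for large $k$, \eqref{shadow} gives $\Delta(\Lambda(x,t'))\ge\kappa-\eps$ for all $x\in I'$ and $\tau\le t'\le\tau'$. Let $\cT'$ be the part of the good tree below $I'$.
\end{proof}

We can now finish the proof. Let $\alpha_0:=\log(R-6R^s)/\log R$. For large $R$ we have $\alpha_0\ge1-R^{-\delta}>1-\delta$. Fix $0<\alpha<\alpha'<\alpha_0$ and a sequence $\eps_i\downarrow0$. We construct a measure $\mu$ in stages. At the start of stage $i$ the mass sits on the roots $I$ of countably many good trees with disjoint interiors, and each root has mass at most $|I|^\alpha$. Stage $1$ starts with a single tree from Corollary~\ref{c2}.

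Let $\cT$ be one of these trees, good from time $\tau$. Spread its mass by dividing equally among children. Every node $J$ then has mass at most $|J|^\alpha$, and at most $|J|^{\alpha'}$ if it is short enough. The resulting measure on $[\cT]$ vanishes on sets of dimension less than $\alpha_0$, so almost every $x_*\in[\cT]$ is typical. Let $1<\lambda<\alpha'/\alpha$. By the Borel--Cantelli lemma, almost every $x_*$ is at distance more than $|J|^\lambda$ from the endpoints of all sufficiently short nodes $J\ni x_*$.

For such an $x_*$, Lemma~\ref{step} with $\eps=\eps_i$ yields arbitrarily short nodes $J\ni x_*$ containing the root $I'$ of a tree $\cT'$, with $|I'|\ge|J|^{\alpha'/\alpha}$ and $\tau'\ge\tau+1$. We admit only those $J$ whose mass is at most $|J|^{\alpha'}$ and on which $\Delta(\Lambda(\cdot,t))$ varies by at most $\eps_i$ for each $t\in[0,\tau]$. The maximal admitted nodes have disjoint interiors and carry all the mass. Move the mass of each of them to its interval $I'$. This mass is at most $|I'|^\alpha$, and stage $i$ is complete.

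Almost every point $x$ for the limiting measure $\mu$ lies in a nested sequence of admitted nodes $J_i$, belonging to trees that are good from times $\tau_i\to\infty$. Each $J_i$ meets the limit set of its tree. So by Lemma~\ref{step} and the choice of $J_i$,
$$
\Big|\min_{\tau_{i-1}\le t\le\tau_i}\Delta(\Lambda(x,t))-\kappa\Big|\le\eps_{i-1}+\eps_i\qquad(i\ge2).
$$
Hence $\cL_\Delta(F(x))=\kappa$.

Let $K$ be a short interval. Consider the intervals of the construction that have length at least $|K|$ but whose immediate successors are shorter than $K$. They have disjoint interiors and carry $\mu$, and each has mass at most $R|K|^\alpha$. At most three of them meet $K$, so $\mu(K)\le3R|K|^\alpha$. By the mass distribution principle the level set has dimension at least $\alpha$. Letting $\alpha\to\alpha_0$ completes the proof of Theorem~\ref{main}.\qed

\section{Concluding remarks}

The argument uses nothing about $\Delta$ beyond its definition, which is why all norms and both types of approximation are covered at once. The price is that Theorem~\ref{ivt} is proved by contradiction. It gives no bound for the time needed to come within $\eps$ of the level $\kappa$. We close with three questions that our method leaves open.

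\medskip\noindent{\em Problem 1.} Determine the longest ray common to all non-degenerate submanifolds of $\R^n$. Is it as long as the ray of $\R^n$ itself?

\medskip\noindent{\em Problem 2.} Can $\kappa^\beta$ in \eqref{dim1} be replaced by $O(\kappa)$? The upper bound in \cite{KW} suggests that this is the true order.

\medskip\noindent{\em Problem 3.} Is there a ray for $\liminf H(\alpha)^{n+1}|x-\alpha|$, where $\alpha$ runs over the algebraic numbers of degree at most $n$? This quantity involves the derivative of the minimal polynomial, and it is not covered by Theorem~\ref{main}.

\end{document}
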